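\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\G}{\mathcal G}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\1}{\mathbf 1}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\HP}{\mathrm{HP}_{\beta,\delta}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\pv}{p.v.}
\renewcommand{\Im}{\operatorname{Im}}

\title{Circular beta ensembles at arbitrary doubling singularities}
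\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
At a pure Fisher--Hartwig singularity, the eigenvalues of a random unitary
matrix converge to the determinantal process with confluent hypergeometric
kernel. We replace the Fisher--Hartwig weight by uniformly doubling measures,
possibly singular, and the exponent $2$ by any $\beta>0$. For $\beta\le2$, the
rescaled point process converges if and only if the rescaled measure does, and
the limit is the unique Gibbs state of the limiting measure. For every $\beta>2$
this is false. It remains true for all $\beta$ when the limiting measure is
smooth at infinity. We also show that the Hua--Pickrell process is universal for
all $\beta$, under a condition on the measure at one point only.
\end{abstract}

\section{Introduction}

Throughout, $\beta>0$, the unit circle is parametrized by $\T=(-\pi,\pi]$, and
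measures on $\T$ are finite and have infinite support.

The $\beta$-ensemble of size $n$ associated with a measure $\mu$ is the
probability proportional to
\begin{equation}\label{ens}
\prod_{j<k}|\e^{\ii\theta_j}-\e^{\ii\theta_k}|^\beta\prod_{j=1}^n\mu(d\theta_j).
\end{equation}
Let $\beta=2$ and let $\mu$ have the Fisher--Hartwig density
\[
w_\delta(\theta)=(2-2\cos\theta)^a\,\e^{-b(\pi\sgn\theta-\theta)},
\qquad \delta=a+\ii b,\quad a>-1/2 .
\]
Then \eqref{ens} is the spectral law of the generalized Ewens measure on $U(n)$.
Bourgade, Nikeghbali and Rouault \cite{BNR} proved that the correlations of the
points $n\theta_j$ converge to those given by a confluent hypergeometric kernel,
closely related to the kernel of Borodin and Olshanski \cite{BO}.

This theorem has been extended in two directions. For $\beta=2$, universality of
the kernel was obtained in \cite{B} by the method of Lubinsky \cite{Lu}.
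Eichinger, Luki\'c and Woracek \cite{ELW} then found the optimal hypothesis for
orthogonal polynomials on the line and related systems: regular variation of the
measure at the point considered. For general $\beta$, the ensemble with weight
$w_\delta$ has a matrix model \cite{BNR2}, and $\{n\theta_j\}$ converges to the
Hua--Pickrell process $\HP$ \cite{AN,LV}. Building on \cite{BH}, Riabov \cite{R}
has characterized $\HP$ by loop equations. He also states, with proof in a
companion paper, its universality on the line for exact Fisher--Hartwig factors
and potentials which are $C^2$ near the singularities \cite[Theorem 2.13]{R}.
Loop equations come from integration by parts, so they require a smooth weight.

\medskip
\textbf{Question 1.} Is $\HP$ universal for every $\beta$ under regular variation
alone?
\medskip

The answer is positive (Corollary \ref{cor:FH}). However, a power with a jump is
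a very special singularity. A measure $\nu\ne0$ on $\R$ or $\T$ is
\emph{doubling} if it is locally finite and $\nu(2J)\le C_0\nu(J)$ for all
intervals $J$. A sequence of measures is \emph{uniformly doubling} if one constant
$C_0$ serves for all of them. This class contains the weights $w_\delta$,
oscillating weights, and purely singular measures. For $\beta=2$, the theory of
de Branges spaces handles these measures and many more \cite{ELW}. It is not
available for other values of $\beta$.

\medskip
\textbf{Question 2.} At an arbitrary point of a doubling measure, is the local
limit of the ensemble determined by the local limit of the measure?
\medskip

Our main result, Theorem \ref{thm:main}, says that it is for all $\beta\le2$.
Let $(\mu_n)$ be uniformly doubling, and let $\nu_n$ be the image of $\mu_n$ under
$\theta\mapsto n\theta$, normalized by $\nu_n([-1,1])=1$. Then for $\beta\le2$,
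\begin{equation}\label{iff}
\{n\theta_j\}\text{ converges in law}\quad\Longleftrightarrow\quad
\nu_n\text{ converges vaguely},
\end{equation}
and the two limits determine each other. The correlation measures converge as
well. For $\beta>2$ the same holds when the limit of $\nu_n$ is smooth at
infinity.

The limiting process is identified as the unique Gibbs state of a log-gas with
reference measure $\lim\nu_n$. For Lebesgue measure, the Gibbs property of
$\mathrm{Sine}_\beta$ is due to \cite{DHLM}, and uniqueness theorems were proved by
Assiotis \cite{A} and by Chabredier and Lebl\'e \cite{CL}. These rely on
translation invariance, which is absent here. We use instead a reflection
principle for the difference of two counting functions.

\medskip
\textbf{Question 3.} Is the restriction $\beta\le2$ necessary?
\medskip

It is: \eqref{iff} fails for every $\beta>2$ (Theorem \ref{thm:fail}). The
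counterexample uses a periodic modulation of the weight. The physics literature
predicts that such a modulation pins the gas exactly when $\beta>2$; see
\cite{Sc}, and \cite{Lew} for the related transition in the correlations.

Section \ref{s:lim} shows, for all $\beta$, that the limit points of the rescaled
ensembles are Gibbs states. Section \ref{s:uniq} deals with uniqueness. The main
theorem and its applications are in Section \ref{s:main}, and the counterexample
is in Section \ref{s:fail}. The classical facts we need are stated in the Appendix.

\section{Limit points of the rescaled ensembles}\label{s:lim}

A configuration $X$ is identified with its counting measure, and measures
converge in the vague topology. We write $\jp z=1+|z|$. The positive constants
$c,C$ may change from line to line.

Given measures $\mu_n$ and scales $\tau_n\to\infty$, let $X_n=\{\tau_n\theta_j\}$
be the rescaled ensemble of size $n$ associated with $\mu_n$. Let $\nu_n$ be a
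positive multiple of the image of $\mu_n$ under $\theta\mapsto\tau_n\theta$. Our
hypothesis is
\begin{equation}\tag{H}
\nu_n\to\nu\text{ with $\nu$ doubling on }\R,\qquad
\nu_n([-R,R])\le CR^D\quad\text{for all $n$ and $R\ge1$}.
\end{equation}
It allows $\mu_n$ to have atoms and gaps. The index $n$ may run through a
subsequence.

\subsection{Gibbs states and their comparison}

A \emph{counting function} of $X$ is a map $h:\R\to\Z$ with
$h(t)-h(s)=X((s,t])$ for $s<t$.

\begin{definition}
A configuration is \emph{tempered with density} $\rho>0$ if, as $|t|,R\to\infty$,
\begin{equation}\label{temp}
h(t)=\rho t+O(\log^2|t|),\qquad
\int_1^R\big(h(t)-h(-t)-2\rho t\big)\frac{dt}t=O(\log R).
\end{equation}
A \emph{Gibbs state for} $(\nu,\rho)$ is the law of a simple point process $X$,
a.s.\ tempered with density $\rho$, with the following property. For each bounded
open interval $I$, given $X\setminus I$ and $X(I)$, the points in $I$ have law
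proportional to
\begin{equation}\label{gibbs}
\prod_{j<k}|x_j-x_k|^\beta\prod_j\e^{\beta V_I(x_j)}\nu(dx_j),\qquad
V_I'(x)=\pv\sum_{y\in X\setminus I}\frac1{x-y}.
\end{equation}
\end{definition}

Ordered log-gases are log-supermodular; see \cite{BKM}. We need a quantitative
version of this fact with two boundary conditions. Put
\[
\mathcal E(v)=\iint_{I^2}\frac{v_+(t)\,v_-(s)}{(t-s)^2}\,ds\,dt .
\]

\begin{lemma}\label{lem:comp}
Let $h,h'$ be counting functions of two simple tempered configurations with the
same density and no point at the ends of $I$. Assume that
\begin{equation}\label{force}
\int_{\R\setminus I}\frac{h(t)-h'(t)}{(t-s)^2}\,dt\ge0\qquad(s\in I).
\end{equation}
Let $Q,Q'$ be the laws of $h,h'$ after resampling in $I$ according to
\eqref{gibbs}. Suppose that $g\vee g'\in\mathcal C$, $g\wedge g'\in\mathcal D$ and
$\mathcal E(g-g')\ge\gamma$ whenever $g\in\mathcal A$ and $g'\in\mathcal B$. Then
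\[
Q(\mathcal A)\,Q'(\mathcal B)\le\e^{-\beta\gamma}\,Q(\mathcal C)\,Q'(\mathcal D).
\]
The same holds with $I=\R$ for two copies of a finite ensemble on $\R$ with any
reference measure, provided $h-h'\ge0$ at infinity.
\end{lemma}

\begin{proof}
Let $I=(b_-,b_+)$. Letting $s\to b_\pm$ in \eqref{force} gives $h\ge h'$ at both
ends. Label the points by $x_j=\inf\{t:g(t)\ge j\}$, and likewise $x'_j$. Passing
from $(g,g')$ to $(g\vee g',g\wedge g')$ in $I$ exchanges $x_j$ and $x_j'$ for $j$
in
\[
S=\{j:\ x_j'<x_j,\ x_j\in I\text{ or }x_j'\in I\}.
\]
Since $h\ge h'$ at the ends, both points lie in $I$ when $j\in S$. The new
configurations are simple and have the same exteriors as the old ones.

In the product of the two weights \eqref{gibbs}, only the pairs $j\in S$,
$k\notin S$ are affected. Each contributes the $\beta$-th power of
\[
\frac{(x_j'-x_k)(x_j-x_k')}{(x_j-x_k)(x_j'-x_k')}
=\exp\int_{x_j'}^{x_j}\int_{x_k}^{x_k'}\frac{dt\,ds}{(t-s)^2},
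\]
where the two intervals of integration are disjoint and the inner one is
oriented. With $v=g-g'$, the sum of the exponents is
\[
\int_I v_-(s)\Big(\int_{\R\setminus I}\frac{v(t)\,dt}{(t-s)^2}
+\int_I\frac{v_+(t)\,dt}{(t-s)^2}\Big)ds\ \ge\ \mathcal E(v).
\]
Here principal values may be taken by labels or by positions, by \eqref{temp}.

Finitely many labels are involved. Clip their coordinates to $[b_-,b_+]$ and
apply the four functions theorem (A2), with the measure
$\nu|_I+\delta_{b_-}+\delta_{b_+}$ in each coordinate. For $I=\R$ the proof is the
same, with $x_j=\pm\infty$ for the unused labels.
\end{proof}

\begin{lemma}\label{lem:fluct}
For $0<R<R'<\pi\tau_n$ and integers $m,k\ge0$,
\[
\P\big(X_n([-R',R'])\le m\big)\,\P\big(X_n([-R,R])\ge m+2k\big)
\le(m+1)\,\e^{-\beta k^2(1-R/R')^2/8}.
\]
\end{lemma}

\begin{proof}
Cut the circle at a point $b\in(-\frac{R+R'}2,-R)$ which is not an atom, and send
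$b$ to infinity by a Cayley transform. This gives an ensemble on $\R$. In the
original variables, the kernel of $\mathcal E$ becomes
$(2\tau_n\sin\frac{t-s}{2\tau_n})^{-2}\ge(t-s)^{-2}$.

Split the first event according to $j=X_n([-R',b))\le m$. Start the counting
function at the value $j+k$ on the first event, and at $0$ on the second. The
difference is then at least $k$ on $[-R',b)$ and at most $-k$ on $[R,R']$. Apply
Lemma \ref{lem:comp}.
\end{proof}

\subsection{The characteristic polynomial}

Assume (H) and put $K=D+2$, $\tau=\tau_n$, $\sigma_n=n/(2\tau)$. For
$X_n=\{x_j\}$ define
\[
f_n(z)=c_n\prod_j\sin\frac{z-x_j}{2\tau},\qquad
\ell_j(x)=\frac{f_n(x)}{2\tau f_n'(x_j)\sin\frac{x-x_j}{2\tau}},\qquad
\Sigma_n=\sum_j\frac1{1+x_j^2},
\]
where $c_n>0$ is such that $\int\jp x^{-K-\beta}|f_n|^\beta d\nu_n=1$. Moving $x_j$
to $x$ multiplies the interaction in \eqref{ens} by $|\ell_j(x)|^\beta$.
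Exchanging the variables $x$ and $x_j$ therefore gives, for $F\ge0$,
\begin{equation}\label{swap}
\E\sum_j\int F(x_j,x,X_n\setminus x_j)\,|\ell_j(x)|^\beta\nu_n(dx)
\le\E\sum_j\int F(x,x_j,X_n\setminus x_j)\,\nu_n(dx).
\end{equation}
Take $F(y,x,Y)=\jp y^{-K}\jp x^{-K}/\sum_{t\in Y\cup\{x\}}\jp t^{-K}$. The right
side is then $\int\jp x^{-K}d\nu_n\le C$. Hence
\[
A_n:=\frac1{1+\Sigma_n}\sum_j\jp{x_j}^{-K}\int\jp x^{-K}|\ell_j(x)|^\beta\nu_n(dx)
\quad\text{satisfies}\quad\E A_n\le C .
\]
The next two lemmas are deterministic. They follow the idea of Krein's theorem on
entire functions whose reciprocal is a sum of simple fractions \cite{Lev}.

\begin{lemma}\label{lem:normal}
Suppose that $A_n$ and $X_n((-1,1))$ are bounded, and that each $X_n$ meets a
fixed interval $[-L,L]$. Then $\Sigma_n$ and $\sigma_n$ are bounded. Along a
subsequence, $\sigma_n\to\sigma$ and $f_n\to f$ locally uniformly. The limit has
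order at most $2$, its zeros $y$ are real with $\sum(1+y^2)^{-1}<\infty$, and for
some $p$,
\begin{equation}\label{fbounds}
|f(z)|\ge c\jp z^{-p}\e^{\sigma\Im z}\quad(\Im z\ge1),\qquad
\int\jp x^{-K-\beta}|f|^\beta d\nu\le1 .
\end{equation}
\end{lemma}

\begin{proof}
Fix an integer $p\ge3+K/\beta$. Since $|x-x_j|\le\jp x\jp{x_j}$, the bound on
$A_n$ gives $|f_n'(x_j)|^{-\beta}\le C(1+\Sigma_n)\jp{x_j}^{K+\beta}$. Thus
\[
\sum_j\jp{x_j}^{-p}|f_n'(x_j)|^{-1}\le B:=C(1+\Sigma_n)^{1+1/\beta}.
\]
The function $P=\e^{\ii\sigma_nz}f_n(z)$ is a polynomial of degree $n$ in
$\zeta=-\ii\tau(\e^{\ii z/\tau}-1)$. Its zeros satisfy
$\frac2\pi|x_j|\le|\zeta_j|\le|x_j|$, and $1/P=\sum r_j/(\zeta-\zeta_j)$ with
$|r_j|=|f_n'(x_j)|^{-1}$. Expanding the terms with $|\zeta_j|>1$ to order $p$ at
the origin, we get
\[
1/P=T+E,\qquad |E(\zeta)|\le\frac{CB\jp\zeta^p}{\dist(\zeta,\{\zeta_j\})},
\]
where $T$ is a polynomial of degree less than $p$.

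Choose a radius in $[L+1,L+2]$ at distance at least $c/(1+\Sigma_n)$ from all
$|\zeta_j|$, and at least $c$ from the moduli of the zeros of $T$. On this circle
$|T|\ge c\|T\|$, where $\|T\|$ is the largest modulus of a coefficient, and
$|E|\le CB(1+\Sigma_n)$. Inside it, $1/P$ has a pole and no zero, so its winding
number is negative. The winding number of $T$ is not negative. Hence $|E|<|T|$
cannot hold on the whole circle, and $\|T\|\le CB(1+\Sigma_n)$. It follows that
\begin{equation}\label{lower}
|P|\ge\frac{c\,\min(1,\dist(\zeta,\{\zeta_j\}))}{(1+\Sigma_n)^{2+1/\beta}\jp\zeta^p}.
\end{equation}

Write $f_n=g\prod_{|x_j|<1}(z-x_j)$ and $\phi=\log|g|$. On $(-1,1)$ we have
$\phi''\le\min(0,C-c\Sigma_n)$. By (H) and the normalization of $f_n$, for large
$n$ there is $t_0\in[-\frac14,\frac14]$ with $\dist(t_0,X_n)\ge c$ and
$\phi(t_0)\le C$. By \eqref{lower}, there are $t_\pm\in\pm[\frac12,\frac34]$ with
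$\phi(t_\pm)\ge-C\log(2+\Sigma_n)$. Concavity yields
$\Sigma_n\le C\log(2+\Sigma_n)$, so $\Sigma_n$ is bounded.

It follows that $\phi,\phi',\phi''$ are bounded at $t_0$. The Hadamard product of
$g$ and the inequality $|(1-w)\e^w|\le\e^{|w|^2/2}$ then give
$|f_n(z)|\le\e^{C\jp z^2}$. By \eqref{lower} at $z=\ii$, $\sigma_n$ is bounded. The
rest follows from the theorems of Montel and Hurwitz, \eqref{lower} and (H).
\end{proof}

\begin{lemma}\label{lem:entire}
The function $f$ has finite exponential type $\pi\rho\ge\sigma$. If $\rho=0$, it is
a polynomial. If $\rho>0$, its zeros form a tempered configuration $X$ with
density $\rho$, and $f'/f=\pv\sum_{y\in X}(z-y)^{-1}$. If $(\mu_n)$ is uniformly
doubling, then $\pi\rho=\sigma$.
\end{lemma}

\begin{proof}
Fix $x\in\R$ and factor out of $f$ the $O(\jp x^2)$ zeros within distance $2$ of
$x$. The other factor has logarithmic derivative $O(\jp x^2)$ on $[x-1,x+1]$. By
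Markov's inequality for polynomials on $[x,x+\jp x^{-2}]$, we have
$|f|\ge c|f(x)|$ on a subinterval of length $c\jp x^{-6}$. Then \eqref{fbounds} and
(A1) give $|f(x)|\le C\jp x^C$.

The function $\log|f|+p\log|z+\ii|+C$ is positive and harmonic for $\Im z>1$, and
$|f(x+\ii y)|$ increases with $|y|$. By Harnack's inequality, $f$ has finite
exponential type, say $\pi\rho$, and $\pi\rho\ge\sigma$ by \eqref{fbounds}. The
Phragm\'en--Lindel\"of principle gives $|f(z)|\le C\jp z^C\e^{\pi\rho|\Im z|}$,
which settles the case $\rho=0$. The Herglotz representation gives the matching
lower bound. So $H(z)=\log f(z)+\ii\pi\rho z$ has real part $O(\log(2+|z|))$ for
$\Im z\ge1$, and therefore
\[
|H'(z)|\le C\log(2+|z|)/\Im z\qquad(\Im z\ge2).
\]

Now $\sum_{y\in X}2/((t-y)^2+4)=\pi\rho-\Im H'(t+2\ii)$. Thus
$X([t,t+1])=O(\log|t|)$. The integral of the left side from $0$ to $t$ is then
$\pi h(t)+O(\log^2|t|)$. The integral of $H'$ is $O(\log^2|t|)$, as one sees by
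raising the path to height $|t|$. This is the first part of \eqref{temp}. The
second part is Jensen's formula, because on the arcs $|z|=R$, $|\Im z|\le1$ we
have $|\log|f(z)||\le C\log R\,\log(2/|\Im z|)$. The difference
$f'/f-\pv\sum(z-y)^{-1}$ is a real constant. It vanishes, as one sees by taking
real parts at $z=\ii y$ with $y\to\infty$.

Finally, let $(\mu_n)$ be uniformly doubling. For a large integer $p'$, let
$M_n=\sup_\R|f_n(x)|/|x+\ii|^{p'}$. By periodicity it is attained at some
$|x_*|\le\pi\tau$. The maximum principle gives
\[
|f_n(z)|\le M_n|z+\ii|^{p'}\e^{\sigma_n\Im z}\qquad(\Im z\ge0).
\]
By symmetry and Cauchy's estimate, $|f_n|\ge M_n|x_*+\ii|^{p'}/2$ within distance
$c$ of $x_*$. By (A1) this neighbourhood has $\nu_n$-mass at least
$c\jp{x_*}^{-C}$, with an exponent independent of $p'$. For $p'$ large, the
normalization of $f_n$ bounds $M_n$. Hence $\pi\rho\le\sigma$.
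\end{proof}

\subsection{The limit points and their density}

\begin{proposition}\label{prop:tri}
Assume \textup{(H)}. Every subsequence has a further subsequence along which one
of the following holds.
\begin{enumerate}
\item[(a)] $X_n$ converges in law to the empty configuration.
\item[(b)] $X_n((-1,1))\to\infty$ in probability.
\item[(c)] $X_n$ converges in law to a Gibbs state for $(\nu,\rho)$, for a constant
$\rho\in(0,\infty)$.
\end{enumerate}
In case \textup{(c)}, $\Sigma_n$ is tight and the correlation measures converge
vaguely. If moreover $(\mu_n)$ is uniformly doubling, then $n/\tau_n\to2\pi\rho$.
\end{proposition}

\begin{proof}
Pass to a subsequence and use Skorokhod's representation. We may assume that
a.s.\ $A_n$ is bounded and $X_n(\varphi)$ converges in $[0,\infty]$, for all
$\varphi$ in a countable dense set of nonnegative continuous functions with
compact support.

If $X_n((-1,1))\to\infty$, put $\rho=\infty$. If $X_n\to\emptyset$, put $\rho=0$.
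Otherwise Lemma \ref{lem:normal} applies along a subsequence. All the limits are
then finite, so it applies to the whole sequence, and $X_n$ converges to the
configuration $X$ of zeros of $f$. In this case Lemma \ref{lem:entire} defines
$\rho$.

Suppose that $\P(\rho<\rho_1)>0$ and $\P(\rho>\rho_2)>0$ with $\rho_1<\rho_2$.
Choose $1<s<\rho_2/\rho_1$. Lemma \ref{lem:fluct} with $R'=sR$,
$m=\lfloor2\rho_1R'\rfloor$ and $k=\lfloor(\rho_2-s\rho_1)R\rfloor$ gives a
contradiction as $n\to\infty$ and then $R\to\infty$. So $\rho$ is constant, and
$\rho=\infty$ is case (b).

Let $\rho<\infty$, and let $I$ be an interval whose ends are a.s.\ not in $X$. In
the conditional law of $X_n$ in $I$, the exterior acts through $|g_n|^\beta$, where
$g_n$ is $f_n$ with the factors vanishing in $I$ removed. On the event $X(I)>0$, a
multiple of $|g_n|$ converges uniformly to $\e^{V_I}$, by Lemmas \ref{lem:normal}
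and \ref{lem:entire}. Since $\nu$ has full support and no atoms, the conditional
laws converge weakly to \eqref{gibbs}. So $X$ is simple and satisfies
\eqref{gibbs} for these $I$, hence for all $I$ by consistency.

If $\rho>0$, this is case (c). If $\rho=0$, then $X$ is finite. For $k\ge1$, the
partition function of $k$ points in $I$ without exterior points tends to
infinity as $I\uparrow\R$. Hence $\P(X(\R)=k,\ X\subset[-L,L])=0$ for all $L$,
which is case (a).

In case (c), Lemma \ref{lem:fluct} bounds all moments of $X_n([-R,R])$, so the
correlation measures converge. The other assertions follow from
Lemmas \ref{lem:normal} and \ref{lem:entire}.
\end{proof}

If $\mu_n(\{0\})=0$, define the \emph{median scale} by taking for $1/\tau_n$ a
median of $\min_j|\theta_j|$. At this scale, cases (a) and (b) are impossible.

\begin{lemma}\label{lem:median}
If $\inf_n\mu_n([-\eps,\eps])/\mu_n(\T)>0$ for every $\eps>0$, then the median
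scale tends to infinity.
\end{lemma}

\begin{proof}
Use \eqref{swap} with $\tau=1$ and $F=1$. It gives
$\E\sum_j\int|\ell_j|^\beta d\mu_n\le n\mu_n(\T)$. If no point lies in
$[-\eps,\eps]$, Lagrange interpolation of $(1+\e^{\ii\theta})^{n-1}$ gives
\[
n\max_j|\ell_j(\theta)|\ge\big(\cos\tfrac\eps4/\cos\tfrac\eps2\big)^{n-1}
\qquad(|\theta|\le\eps/2).
\]
So the probability of this event tends to $0$.
\end{proof}

\begin{proposition}\label{prop:scale}
Assume \textup{(H)}, with $(\mu_n)$ uniformly doubling and
$n/\tau_n\to2\pi\rho\in(0,\infty)$. Then only case \textup{(c)} occurs, with this
value of $\rho$.
\end{proposition}

\begin{proof}
Let $\tau_n'$ be the median scale. By Lemma \ref{lem:median} and (A1), (H) holds at
this scale along a further subsequence of any subsequence. By
Proposition \ref{prop:tri}, we may assume that case (c) holds at this scale and
that $n/\tau_n'$ has a limit in $(0,\infty)$. Then so has $\tau_n/\tau_n'$, which
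excludes (a) and (b) at the scale $\tau_n$.
\end{proof}

\begin{corollary}\label{cor:exist}
For every doubling $\nu$ and $\rho>0$, there is a Gibbs state for $(\nu,\rho)$ with
the following property. For each $\eps>0$ there are $\ell,M$ such that, for all
$t\in\R$,
\begin{equation}\label{unif}
\P\big(X([t-\ell,t+\ell])\ge1,\ S_t(X)\le M\big)\ge1-\eps,\qquad
S_t(X):=\sum_{x\in X}\frac1{1+(x-t)^2}.
\end{equation}
\end{corollary}

\begin{proof}
Let $\tau_n=n/(2\pi\rho)$. Restrict $\nu$ to $[-\pi\tau_n/2,\pi\tau_n/2]$ and extend
it to the circle by reflection. The resulting $\mu_n$ are uniformly doubling. Let
$X$ be a limit point of $X_n$.

Suppose that \eqref{unif} fails for some $\eps$, for every $\ell=M=k$, at points
$t_k$. The complementary events are open. So they have probability greater than
$\eps$ for ensembles of large sizes $n_k$, rotated to bring $t_k$ to the origin.
The rotated measures are uniformly doubling. This contradicts
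Proposition \ref{prop:scale} and the tightness of $\Sigma_n$.
\end{proof}

\section{Uniqueness of the Gibbs state}\label{s:uniq}

In this section $\nu$ is doubling. Put $Z_r=\frac1r\int_r^{2r}X((0,t])\,dt$.

\begin{definition}
A Gibbs state is \emph{rough} if
$\sup_{k\in\R}\P\big(|Z_r-k|\le(\log r)^{1/3}\big)\to0$ as $r\to\infty$.
\end{definition}

\subsection{A reflection principle}

The following criterion is in the spirit of Sheffield's cluster swapping for
random surfaces \cite{Sh}.

\begin{proposition}\label{prop:uniq}
If one Gibbs state for $(\nu,\rho)$ is rough, then it is the only one.
\end{proposition}

\begin{proof}
Let $X,X'$ be independent samples of two Gibbs states, the first one rough. Let
$N\to\infty$ and put
\[
\lambda=\log N,\qquad \omega=\lambda^{1/20},\qquad \eps_0=2^{-9}.
\]
Normalize the counting functions by $h(N^3)=h'(N^3)=0$. Set $u=h-h'$ and
$\bar u(t)=\frac1t\int_0^tu$. By \eqref{temp}, with probability tending to $1$, both
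$h(t)$ and $h'(t)$ are within $\log^3(N+|t|)$ of $\rho(t-N^3)$ for all $t$, and
\begin{equation}\label{jensen}
\Big|\int_0^R\big(u(t)-u(-t)\big)\frac{dt}t\Big|\le\lambda\omega\qquad(R\le N^3).
\end{equation}
In Steps 1--3 we work on this event. Then $u$, $\bar u$ and $t\bar u'(t)$ are
$O(\lambda^3)$ for $|t|\le N^3$. So $\bar u$ varies by $o(1)$ between consecutive
points of the grid $\pm(1+\lambda^{-4})^{\Z}$. A \emph{scale} is a grid point in
$[N,N^2]$. We call $t,t'$ \emph{neighbours} if $|t|,|t'|\ge1$ and
$\frac12\le|t/t'|\le2$; their signs may differ.

Say that $k$ is \emph{low at scale} $r$ if there is a rational
$b_+\in(\eps_0r,r)$ with
\begin{equation}\label{cut}
\int_{b_+}^\infty\frac{u(t)-k}{(t-s)^2}\,dt\ge0\qquad(-r\le s<b_+),
\end{equation}
and a rational $b_-\in(-r,-\eps_0r)$ with the mirror property. Smaller numbers are
then low too. Define \emph{high} by reversing the inequalities.

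If an integer $k$ is low, then $I=(b_-,b_+)$ satisfies \eqref{force} for $h$ and
$h'+k$. We may apply Lemma \ref{lem:comp} in this random interval. Indeed,
restrict $b_\pm$ to $\frac1{m!}\Z$ and choose the outermost admissible values. The
event that a given $I$ is chosen depends only on $h,h'$ outside $I$. We condition
on these data, sum over $I$, and let $m\to\infty$.

\medskip\noindent\emph{Step 1: $\bar u$ does not cross a low or high level
abruptly.} With probability tending to $1$, the following holds for all integers
$k$ and scales $r$. If $k$ is low or high at scale $r$, there are no neighbours
$t,t'\in[-\eps_0r,\eps_0r]$ with
\[
\bar u(t)\ge k+\omega,\qquad \bar u(t')\le k-\omega .
\]
To see this, round $t,t'$ towards $0$ to grid points. Fix $k,r,t,t'$, and the
integer parts of the means of $h$ and $h'$ between $0$ and $t$ and between $0$ and
$t'$. There are $\lambda^{O(1)}$ relevant choices. Each defines a product event on
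which $\mathcal E(u-k)\ge c\omega^2$. By Lemma \ref{lem:comp}, the total
probability is at most $\lambda^{O(1)}\e^{-c\omega^2}\to0$. We assume this property
in Step 3.

\medskip\noindent\emph{Step 2: a criterion for being low.} Let $\Delta\ge1$. Suppose
that
\begin{itemize}
\item $\bar u(t)\ge k_0$ for $\eps_0r\le|t|\le\lambda^4r$;
\item $\bar u(\pm2\eps_0r)\le k_0+10\Delta$;
\item the means of $\bar u$ over $[r/4,r]$ and $[-r,-r/4]$ are at least
$k_0+\Delta$.
\end{itemize}
Then $k=k_0+\Delta/32$ is low at scale $r$.

Indeed, integration by parts gives
\[
\Phi(t):=\int_0^t\frac{u(s)-k}{(s+r)^2}\,ds
=\frac{t(\bar u(t)-k)}{(t+r)^2}+2\int_0^t\frac{s(\bar u(s)-k)}{(s+r)^3}\,ds .
\]
The values beyond $\lambda^4r$ lower this by at most $O(1/(\lambda r))$. Since
$s/(1+s)^3\ge1/8$ on $[1/4,1]$, we get for all $t\ge r$
\[
\Phi(t)-\Phi(2\eps_0r)\ge\frac\Delta r\Big(\frac3{16}-\frac2{32}-20\eps_0-o(1)\Big)
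\ge\frac{c}{r}.
\]
The function $\Phi$ is continuous and piecewise monotone. So there is an interval
of points $b\in(2\eps_0r,r)$ such that $\Phi\ge\Phi(b)$ on $[b,\infty)$. For such a
$b$, \eqref{cut} follows by parts, because $(t+r)^2/(t-s)^2$ is nonincreasing in
$t$. The left side is symmetric, and there is a mirror criterion for being high.
In particular:
\begin{equation}\label{osc}
\text{if }|\bar u(t)-y|\le\Delta\text{ for }\eps_0r\le|t|\le\lambda^4r,
\text{ then $y-2\Delta$ is low and $y+2\Delta$ is high.}
\end{equation}

\medskip\noindent\emph{Step 3: low and high levels come close.} For $R\le N^2/2$, let
$k_-(R)$ be the largest integer which is low at some scale $r\ge R$. Let $k_+(R)$
be the smallest integer which is high at some scale $r\ge R$. The function
$W=k_+-k_-$ is nondecreasing, and $W\le C\lambda^3$ by \eqref{osc}. We claim that
\begin{equation}\label{window}
W(N^{3/2})\le\lambda^{1/4}.
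\end{equation}
Assume not, and put $\Lambda=\exp(\lambda^{9/10})$. It suffices to show that
$W(R/\Lambda^5)\le0.99\,W(R)$ whenever $R/\Lambda^5\ge N^{3/2}$, since this can be
iterated $c\lambda^{1/10}$ times. Write $k_\pm$ and $W$ for the values at $R$.

First,
\begin{equation}\label{inwin}
k_--\omega^2\le\bar u(t)\le k_++\omega^2\qquad(R/\Lambda^4\le|t|\le R/\Lambda).
\end{equation}
Suppose for instance that $\bar u(t_0)>k_++\omega^2$, and let $r$ be the scale
nearest to $|t_0|$. By Step 1, as long as $\bar u\ge k_++2\omega+2$, it changes by at
most $2\omega+2$ between neighbours. Hence
$|\bar u(t)-\bar u(t_0)|\le C\omega\log\lambda$ for $\eps_0r\le|t|\le\lambda^4r$. By
\eqref{osc}, $k_+$ is low at scale $r$. Then $W(N^{3/2})\le0$, a contradiction.

Next, let $q(r)$ be the mean of $\bar u$ over $[r/4,r]$ minus its mean over
$[-r,-r/4]$. This continuous function is an average of dilates of $u(t)-u(-t)$.
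By \eqref{jensen}, the integral of $q(r)\,dr/r$ over $[R/\Lambda^3,R/\Lambda^2]$ has
modulus at most $2\lambda\omega$. So some scale $r$ in this range has
$|q(r)|\le3\lambda^{3/20}=o(W)$.

Thus the two means are both at least $k_-+W/3$, or both at most $k_+-W/3$. In the
first case, \eqref{inwin} and Step 2, with $k_0=k_--\omega^2$ and $\Delta=W/3$, give
a low integer exceeding $k_-+W/100$. The second case is symmetric. This proves
\eqref{window}.

\medskip\noindent\emph{Step 4: reflection.} Let $r$ be the scale nearest to
$N^{5/4}$, and put
\[
y=\Big\lfloor\frac1r\int_r^{2r}u\Big\rfloor=\lfloor2\bar u(2r)-\bar u(r)\rfloor,
\qquad d=\lceil2\lambda^{3/10}\rceil .
\]
By Step 1 and \eqref{window}, $\bar u$ changes by at most
$\lambda^{1/4}+2\omega+2$ between neighbours of modulus at most $\eps_0N^{3/2}$. So,
by \eqref{osc}, with probability tending to $1$, $y-d$ is low and $y+d$ is high at
scale $r$. These two levels depend only on $u$ outside $(-r,r)$, so the
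conditioning described above applies to them.

Fix points $t_0<\dots<t_m$, one of which is $0$. Let $\xi=(X((t_{i-1},t_i]))_i$ and
define $\xi'$ likewise. Fix two values $\alpha,\alpha'$ and let $L$ be the sum of
all their entries. Let $k=y-d$ be low, and apply Lemma \ref{lem:comp} to $h$ and
$h'+k$, with the events
\[
\{h(0)=i,\ \xi=\alpha\},\qquad\{h'(0)+k=i',\ \xi'=\alpha'\},\qquad i\le i'-L .
\]
On these events $h\le h'+k$ at $t_0,\dots,t_m$, so taking the maximum and the minimum
exchanges the two sets of values. Summing over $i,i'$ gives
\[
\P(u(0)\le y-d-L,\ \xi=\alpha,\ \xi'=\alpha')
\le\P(u(0)\ge y-d,\ \xi=\alpha',\ \xi'=\alpha)+o(1).
\]
Add the mirror inequality for the high level $y+d$. We obtain
\[
\P(\xi=\alpha)\P(\xi'=\alpha')\le\P(\xi=\alpha')\P(\xi'=\alpha)
+2\P(|y-u(0)|\le d+L)+o(1).
\]
Now $y-u(0)=\lfloor Z_r-Z_r'\rfloor$. By roughness and independence, the last two
terms vanish in the limit. Summing the limiting inequality over $\alpha'$ gives
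$\P(\xi=\alpha)\le\P(\xi'=\alpha)$ for every $\alpha$. Hence $X$ and $X'$ have the same
law.
\end{proof}

\subsection{Measures which are smooth at infinity}

We call $\nu$ \emph{smooth at infinity} if, outside a compact set, it has a
positive $C^2$ density $w$ with $(\log w)''(x)=O(x^{-2})$. The next proof uses the
two opposite translations of Fr\"ohlich and Pfister \cite{FP}, a method applied to
$\mathrm{Sine}_\beta$ in \cite{AS,CL}.

\begin{proposition}\label{prop:smooth}
If $\nu$ is smooth at infinity, then every Gibbs state is rough, for all $\beta>0$.
\end{proposition}

\begin{proof}
Take a smooth $g$ supported in $[\frac12,2]$ and equal to $1$ on
$[\frac34,\frac32]$. Put $\psi(x)=g(\log|x|/\log r)$ and $T_s(x)=x+s\psi(x)$, where
$|s|\le(\log r)^{2/5}$. For large $r$, a change of variables in \eqref{gibbs} gives
$\P(X\in\mathcal A)=\E[J_s\1_{\mathcal A}(T_sX)]$, with
\[
J_s=\pv\prod_{\{x,y\}\subset X}(1+sD(x,y))^\beta
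\prod_{x\in X}(1+s\psi'(x))\frac{w(T_sx)}{w(x)},\qquad
D(x,y)=\frac{\psi(x)-\psi(y)}{x-y}.
\]
The second product is over the points in the support of $\psi$.

Let $G_M$ be the event that $|h(t)-h(0)-\rho t|\le M\log^2(2+|t|)$ for all $t$. For
$|y|\le|x|$, $D(x,y)$ vanishes unless $|x|\ge\sqrt r$ and $|y|\le r^2$, and
\[
|D(x,y)|\le\frac{C}{|x|\log r}\Big(1+\log\frac{|x|}{\max(1,|y|)}\Big).
\]
On $G_M$ it follows that $\sum D^2\le C_M/\log r$. The terms of first order in $s$
cancel in $J_sJ_{-s}$, so
\[
\log(J_sJ_{-s})\ge-C_Ms^2\big(1/\log r+r^{-1/2}\big)=o(1).
\]
Thus $J_s+J_{-s}\ge1$ on $G_M$ for large $r$. On $G_M$ we also have
$Z_r(T_sX)=Z_r(X)-\rho s+o(1)$. With $\Delta=(\log r)^{1/3}$, this gives
\[
\P(G_M,\ |Z_r-k|\le\Delta)\le\sum_\pm\P(|Z_r-k\pm\rho s|\le\Delta+1).
\]
For $s=3j\Delta/\rho$, $j=1,\dots,m$, the events on the right are disjoint. So the
left side is at most $1/m$ for large $r$. Let $m$ and then $M$ tend to infinity.
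\end{proof}

\subsection{Arbitrary doubling measures when $\beta\le2$}

A general doubling measure can be singular with respect to its translates, so
the points cannot be shifted. We write the gas as a mixture of determinantal
processes instead, by a Gaussian (Hubbard--Stratonovich) transformation. This is
where $\beta\le2$ is used.

\begin{lemma}\label{lem:one}
Let $J_t=[t-\ell-3,t+\ell+3]$ and $g=\e^\psi\prod_{i=1}^m|x-z_i|^{\alpha_i}$, with
$m\le M$, $z_i\in\R$, $0\le\alpha_i\le2$, and $|\psi''|\le M$ on $J_t$. The
probability proportional to $g\nu$ on $J_t$ gives mass at most $Cs^\alpha$ to each
interval of length $s$ in $[t-\ell-2,t+\ell+2]$. Here $C$ and $\alpha>0$ depend
only on $\ell$, $M$ and the doubling constant.
\end{lemma}

\begin{proof}
On $J_t$, $\psi$ is affine up to a bounded error. Take the unit interval at the end
of $J_t$ where the affine part is largest. It contains an interval of length $c$
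at distance at least $c$ from all the $z_i$. There,
$g\ge c\sup_{|x-t|\le\ell+2}g$. Apply (A1).
\end{proof}

\begin{proposition}\label{prop:hot}
If $\beta\le2$, the Gibbs state of Corollary \ref{cor:exist} is rough.
\end{proposition}

\begin{proof}
Let $I=(-r,r)$ and $\gamma=1-\beta/2\ge0$. Fix $\eps>0$ and take $\ell,M$ from
\eqref{unif}. Constants may depend on $\eps$, but not on $r$ or $t$.

\medskip\noindent\emph{Step 1: the mixture.} For $\eta>0$ put
$\kappa(s)=\gamma\log(1+s^2/\eta^2)$. Up to a constant factor,
\[
|s|^\beta=s^2\,\e^{-\kappa(s)}\,(1+\eta^2/s^2)^\gamma .
\]
Given $X$, join each pair of points of $X\cap I$ at distance $s$ independently,
with probability $1-(1+\eta^2/s^2)^{-\gamma}\le\eta^2/s^2$. Let $Y$ be the set of
isolated points of this graph, $Y^*=(X\cap I)\setminus Y$ and $m=|Y|$. Given
$X\setminus I$, $Y^*$ and $m$, the law of $Y$ is proportional to
\[
\prod_{j<k}(y_j-y_k)^2\e^{-\kappa(y_j-y_k)}\prod_jw_0(y_j)\nu(dy_j),\qquad
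w_0(y)=\e^{\beta V_I(y)}\prod_{x\in Y^*}(y-x)^2\e^{-\kappa(y-x)}.
\]
We have $\kappa(s)=2\gamma\int_0^\infty(1-\cos\xi s)\e^{-\eta\xi}d\xi/\xi$. So
$\kappa(x)+\kappa(y)-\kappa(x-y)$ is the covariance of a smooth centred Gaussian
process $G_0$ with stationary increments. Take $G_0$ independent of the rest and
put
\[
G=G_0+\sum_{y\in Y}\operatorname{Cov}(G_0(\cdot),G_0(y)).
\]
By the Cameron--Martin formula, the conditional density of $G$ with respect to the
law of $G_0$ is
$\exp\big(\sum_j(G-m\kappa)(y_j)+\sum_{j<k}\kappa(y_j-y_k)\big)$.

Let $\G$ be generated by $X\setminus I$, $Y^*$, $m$ and $G$. Given $\G$, the factors
$\e^{-\kappa(y_j-y_k)}$ cancel, and $Y$ is the $\beta=2$ ensemble on $I$ associated
with the measure $w=w_0\e^{G-m\kappa}\nu$. Let $\mathcal K$ be its kernel. Note that
\begin{equation}\label{G2}
(G-m\kappa)''=G_0''-\sum_{y\in Y}\kappa''(\cdot-y),\qquad
|\kappa''(s)|\le\frac{C_\eta}{1+s^2}.
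\end{equation}

\medskip\noindent\emph{Step 2: local fluctuations.} Let
$\varphi_t(x)=(\ell+1-|x-t|)_+$. We claim that there are $\eta,c>0$ such that
\begin{equation}\label{locvar}
\P\big(\Var(Y(\varphi_t)\mid\G)<c\big)\le10\eps\qquad\text{whenever }J_t\subset I.
\end{equation}
Condition on all points of $X$ except one point $x\in J_t$. If
$S_t(X\setminus x)\le M$, Lemma \ref{lem:one} applies to the law of $x$, with a
larger constant in place of $M$, and $X(J_t)\le C$. Sum over the choice of $x$. The
probability that $S_t(X)\le M$ and some point of $[t-\ell,t+\ell]$ has another point
within distance $s_0$ is thus at most $Cs_0^\alpha$. Choose $s_0$ to make this at
most $\eps$.

Next choose $\eta$ so small that, with probability at least $1-3\eps$, we have
$S_t(X)\le M$ and $Y$ meets $[t-\ell,t+\ell]$. The process $G_0''$ is stationary. By
\eqref{G2}, at a further cost $\eps$ we also have $|(G-m\kappa)''|\le C$ on $J_t$.

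Now condition on $\G$ and on all points of $Y$ except one, $y\in J_t$. If
$S_t(X\setminus y)\le M$ and the last bound holds, Lemma \ref{lem:one} applies to
the law of $y$. For $|y-t|\le\ell$, the event
$|Y(\varphi_t)-\E(Y(\varphi_t)\mid\G)|\le s$ confines $y$ to two intervals of length
$2s$. So this event has probability at most $4\eps+Cs^\alpha\le5\eps$ for small $s$.
Chebyshev's inequality gives \eqref{locvar} with $c=s^2/2$.

\medskip\noindent\emph{Step 3: fluctuations at every scale.} By the
Christoffel--Darboux formula, $(x-y)\mathcal K(x,y)=\det(p(x),p(y))$ for a
polynomial map $p:\R\to\R^2$. For an interval $B\subset I$, put
$M_B=\int_Bpp^{\mathsf T}dw$ and $d_B=\sqrt{\det M_B}$. Then
\begin{equation}\label{cd}
\iint_{B\times B'}(x-y)^2\mathcal K^2\,dw\,dw
=\operatorname{tr}\big(\operatorname{adj}(M_B)M_{B'}\big)\ge2d_Bd_{B'} .
\end{equation}

Let $B=\pm[L,2L]\subset I$ and $Y\ne\emptyset$. Multiplying $p$ by a matrix of
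determinant $1$, we may assume that $M_B=d_B\mathrm{Id}$. Put
\[
m_t=\int_B\frac{|p(y)|^2\,dw(y)}{1+(y-t)^2},\qquad\text{so that}\qquad
\sum_{t\in\Z}m_t\le Cd_B .
\]
For $J_t\subset B$, (A3) and the bound $|x-y||\mathcal K(x,y)|\le|p(x)||p(y)|$ give
\begin{equation}\label{split}
\Var(Y(\varphi_t)\mid\G)\le Cm_t^2+C\iint_{J_t\times(I\setminus B)}\mathcal K^2\,dw\,dw .
\end{equation}
The sum of the last terms over $t\in\Z$ is at most $C\Var(Y(B)\mid\G)$.

This variance is at most $\sqrt L$ with probability tending to $1$ as
$L\to\infty$, uniformly in $r$. Indeed, $X(B)-Y(B)$ is $\G$-measurable. So when the
variance is larger, (A3) bounds $\P(|X(B)-\rho L|\le\log^3L\mid\G)$ by
$CL^{-1/4}\log^3L$. But the unconditional probability tends to $1$, by \eqref{temp}.

By \eqref{locvar}, with probability at least $1-20\eps$, the left side of
\eqref{split} is at least $c$ for half of the integers $t$ with $J_t\subset B$. So
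for $L\ge L_0$, with probability at least $1-21\eps$, we have $m_t\ge c$ for $L/4$
values of $t$, and hence $d_B\ge cL$.

With probability at least $1-84\eps$, this holds on both sides of the origin for
half of the dyadic $L\in[L_0,r/2)$. Then \eqref{cd} gives
\[
\Var\big(Y((0,r))\mid\G\big)\ge\sum_L\iint_{[L,2L]\times[-2L,-L]}\mathcal K^2\,dw\,dw
\ge c\log r .
\]
Since $Z_r-Y((0,r))$ is $\G$-measurable, (A3) yields
\[
\P\big(|Z_r-k|\le(\log r)^{1/3}\big)\le84\eps+C(\log r)^{-1/6}.\qedhere
\]
\end{proof}

\section{Universality}\label{s:main}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
Let $\nu$ be a doubling measure on $\R$. Assume that $\beta\le2$, or that $\nu$ is
smooth at infinity.
\begin{enumerate}
\item For each $\rho>0$ there is exactly one Gibbs state $\Pi_{\nu,\rho}$ for
$(\nu,\rho)$.
\item Let $(\mu_n)$ be uniformly doubling, $\tau_n=n$ and
$\nu_n([-1,1])=\nu([-1,1])$. Then $X_n$ converges in law to $\Pi_{\nu,1/2\pi}$ if
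and only if $\nu_n\to\nu$. In that case the correlation measures converge vaguely.
\item For arbitrary $\mu_n,\tau_n$ satisfying \textup{(H)}, every limit point in
law of $X_n$ is the empty configuration or one of the $\Pi_{\nu,\rho}$. If $\tau_n$
is the median scale, then $X_n$ is tight and the empty limit does not occur.
\end{enumerate}
In particular, \eqref{iff} holds for all $\beta\le2$.
\end{theorem}

\begin{proof}
Part 1 follows from Corollary \ref{cor:exist} and Propositions \ref{prop:uniq},
\ref{prop:smooth} and \ref{prop:hot}. Part 3 and the sufficiency in part 2 then
follow from Propositions \ref{prop:tri} and \ref{prop:scale}.

For the necessity, let $\nu'$ be a limit point of $\nu_n$; it is doubling by (A1).
By Proposition \ref{prop:scale}, the limit of $X_n$ is a Gibbs state for both $\nu$
and $\nu'$. Compare the two formulas \eqref{gibbs} on an event $X(I)=k\ge1$ of
positive probability. They show that $\nu^{\otimes k}$ and $\nu'^{\otimes k}$ are
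proportional on $I^k$. Hence $\nu'=\nu$.

Finally, let $\beta\le2$ and suppose that $X_n$ converges. Its limit is
$\Pi_{\nu,1/2\pi}$ for any limit point $\nu$ of $\nu_n$, so part 2 gives \eqref{iff}.
\end{proof}

\subsection{Applications}

The weight $w_\delta$ is doubling. Its rescalings converge to
$\nu_\delta=|x|^{2a}\e^{-\pi b\sgn x}dx$, which is smooth at infinity. So
$\HP=\Pi_{\nu_\delta,1/2\pi}$. For $\beta=2$ this is the determinantal process of
\cite{BNR}.

\begin{corollary}\label{cor:FH}
Let $\beta>0$ and $\delta=a+\ii b$ with $a>-1/2$. Let $\mu$ be any measure on $\T$
such that, as $r\downarrow0$,
\begin{equation}\label{RV}
\frac{\mu([-sr,sr])}{\mu([-r,r])}\to s^{2a+1}\quad(s>0),\qquad
\frac{\mu([0,r])}{\mu([-r,0])}\to\e^{-2\pi b}.
\end{equation}
Then there are deterministic $\tau_n\to\infty$ such that $\{\tau_n\theta_j\}$
converges to $\HP$, in law and in the sense of correlation measures. If $\mu$ is
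doubling, one can take $\tau_n=n$, and \eqref{RV} is also necessary for convergence
at this scale.
\end{corollary}

\begin{proof}
By \eqref{RV}, $\mu(\{0\})=0$ and $\mu([-2r,2r])\le C\mu([-r,r])$ for all $r$. So
(H) holds with $\nu=\nu_\delta$ for any scales tending to infinity, in particular
for the median scale (Lemma \ref{lem:median}). Since $\nu_\delta$ is homogeneous,
the states $\Pi_{\nu_\delta,\rho}$ are the dilates of $\HP$.

At the median scale, every limit point is such a dilate, for which $1$ is a median
of $\dist(0,X)$. By \eqref{gibbs}, the law of $\dist(0,X)$ charges every interval of
$(0,\infty)$, so its median is unique. This determines the dilation. It remains to
multiply the scale by a constant. The last assertion is part 2 of
Theorem \ref{thm:main}.
\end{proof}

\begin{remark}
\begin{enumerate}
\item For all $\beta$, Theorem \ref{thm:main} covers merging singularities
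$w_\delta(\theta-s/n)\,w_{\delta'}(\theta+s/n)$ with
$\operatorname{Re}(\delta+\delta')>-1/2$.
\item For $\beta\le2$ and a fixed doubling measure, possibly singular, it describes
the limit points at every point of the circle. They are exactly the
$\Pi_{\nu,1/2\pi}$, where $\nu$ runs over the tangent measures at that point.
\item We give no rate of convergence. Limiting measures with gaps, such as hard
edges, are not covered; for $\beta=2$ see \cite{ELW}. Nor do we treat the varying
weights $\e^{-nV}$ on the line considered in \cite{R}.
\end{enumerate}
\end{remark}

\section{Failure of universality for $\beta>2$}\label{s:fail}

\begin{theorem}\label{thm:fail}
For every $\beta>2$ there is a uniformly doubling sequence $(\mu_n)$ such that, at
the scale $\tau_n=n$, $\nu_n$ converges to a measure $\nu$ but $X_n$ does not
converge in law. In particular $(\nu,1/2\pi)$ has at least two Gibbs states.
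\end{theorem}

We use a weight with $N$ narrow peaks and a power singularity at the origin. With
$N$ points, the peak at the origin is occupied. With $N-1$ points, the vacancy is
bound to the origin, essentially because $\sum j^{-\beta/2}<\infty$. The proof is a
Peierls argument with the multiscale contours of Fr\"ohlich and Spencer
\cite{FS}. Multiscale arguments reaching the critical coupling in related models
are in \cite{IN,MK}.

\subsection{The weight}

We work on $\R/N\Z$, with $N$ large and distance $d(x,y)$. Put
$\kappa(r)=(\pi/N)^2\sin^{-2}(\pi r/N)$, so that $1\le r^2\kappa(r)\le\pi^2/4$ for
$r\le N/2$. Equip the arcs $J=[x,x+r]$, $1\le r\le N/2$, with the measure
$dJ=\kappa(r)\,dx\,dr$. For $d=d(x,y)$, define
\[
U(d)=\frac12\int(\1_J(x)-\1_J(y))^2\,dJ=\int_1^{N/2}\min(d,r)\,\kappa(r)\,dr .
\]
Differentiating in $d$ shows that $\log\sin(\pi d/N)=U(d)-\chi(d)+\text{const}$.
Here $\chi\ge0$, $\chi=0$ on $[1,N/2]$, and $\chi(d)=\log(1/d)+O(1)$ on $(0,1]$. If
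$q$ has total mass $0$, then $\int q(J)\,dJ=0$, and hence for any finite measure $q'$
\begin{equation}\label{arcs}
\iint U(d(x,y))\,q(dx)\,q'(dy)=-\int q(J)\,q'(J)\,dJ .
\end{equation}

Let $\eta>0$ be small and $\vartheta=\eta^{2/\beta}$. The \emph{cell} of a site
$j\in\Z/N\Z$ is $[j-\frac12,j+\frac12)$, and its \emph{peak} is
$[j-\frac\vartheta2,j+\frac\vartheta2]$. Let $w=1/\vartheta$ on the peaks and
$w=\eta^2$ elsewhere, and then multiply $w$ by $\eta$ on the cell of $0$. The
reference measure is
\[
\e^{\beta U(d(x,0))/2}\,w(x)\,dx .
\]
Its density is comparable to $(1+d(x,0))^{\beta/2}$ uniformly in $N$, and converges
as $N\to\infty$. Let $\mu_n$ be its image on $\T$, with $N=n$ for even $n$ and
$N=n+1$ for odd $n$. Then $(\mu_n)$ is uniformly doubling and $\nu_n$ converges.

Let $\Xi$ be the set of all sites if $n=N$, and the set of nonzero sites if $n=N-1$.
A site of $\Xi$ is \emph{regular} if its cell contains exactly one point, and this
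point lies in the peak. A site outside $\Xi$ is regular if its cell is empty. The
other sites are \emph{defects}. We shall prove that for small $\eta$, uniformly in
$n$,
\begin{equation}\label{goal}
\P(0\text{ is a defect})\le1/4 .
\end{equation}
Then the peak at $0$ is occupied with probability at least $3/4$ for even $n$, and
its cell is empty with probability at least $3/4$ for odd $n$. With
Proposition \ref{prop:scale}, this proves Theorem \ref{thm:fail}.

\subsection{Contours and their energy}

Fix $\eps\in(0,\frac16)$ with $p:=\beta(1-4\eps)/2>1$, and let $M$ be large. The
\emph{charge} of a site $j$ is the number of points in its cell minus $\1_\Xi(j)$. A
set $\Gamma$ of sites is \emph{neutral} if its total charge is $0$. Its \emph{size}
is $s(\Gamma)=|\Gamma|(1+l)$, where $l$ is the length of a shortest arc containing
it.

Partition the defects into nonempty neutral sets, called \emph{contours}, such that
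\[
\dist(\Gamma,\Gamma')\ge M\min(s(\Gamma),s(\Gamma'))^{1+\eps}\qquad(\Gamma\ne\Gamma'),
\]
with as many parts as possible. By maximality, every nonempty neutral proper
subset $C$ of a contour $\Gamma$ satisfies
\begin{equation}\label{irred}
\dist(C,\Gamma\setminus C)<Ms(C)^{1+\eps}.
\end{equation}

Call $\Gamma$ \emph{central} if $\dist(\Gamma,0)\le4Ms(\Gamma)^{1+\eps}$. If $0$ is a
defect, there is a central contour. Choose one of largest size, $\Gamma$. Every
other contour satisfies
\begin{equation}\label{far}
\dist(\Gamma,\Gamma')\ge\tfrac14Ms(\Gamma')^{1+\eps}.
\end{equation}
This is clear if $s(\Gamma')\le2s(\Gamma)$. Otherwise $\Gamma'$ is not central, while
$\Gamma$ lies within $5Ms(\Gamma)^{1+\eps}\le\frac52Ms(\Gamma')^{1+\eps}$ of $0$.

Put $k=|\Gamma|$. Let $g_i$ be the gaps between consecutive sites of
$\Gamma\cup\{0\}$, with one largest gap omitted, and let $G=\sum\log g_i$. Let
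$X^\circ$ be obtained from the configuration $X$ by emptying the cells of $\Gamma$
and putting one point anywhere in each peak of $\Gamma\cap\Xi$. By neutrality it has
$n$ points. Define
\[
\mathcal H(X)=\beta\sum_{i<j}U(d(x_i,x_j))+\frac\beta2\sum_iU(d(x_i,0)).
\]

\begin{lemma}\label{lem:energy}
For $M$ large and $\eta$ small,
$\mathcal H(X)-\mathcal H(X^\circ)\le-pG+Ck$, where $C$ does not depend on $\eta$ or
$N$.
\end{lemma}

\begin{proof}
Put $q=X-X^\circ$ and $q'=X^\circ-\Xi$. Both have total mass $0$. The potential
$\sum_jU(d(x,j))=\log|\sin\pi x|+\sum_j\chi(d(x,j))+\text{const}$ has bounded
oscillation. So \eqref{arcs} gives
\[
\mathcal H(X)-\mathcal H(X^\circ)
=-\frac\beta2\Big(E+2\int q(J)q'(J)\,dJ\Big)+O(k),\qquad
E=\int q(J)\big(q(J)\pm\1_J(0)\big)\,dJ,
\]
with the sign $+$ if $n=N$ and $-$ otherwise. The integrand of $E$ is nonnegative,
because $q(J)$ is an integer.

\medskip\noindent\emph{A) The self-energy.} For $r\ge1$, cut $\Gamma\cup\{0\}$ at the
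omitted gap and at all gaps $g_i>r$. The pieces not containing $0$ are the
$r$-\emph{clusters}. There are $\#\{i:g_i>r\}$ of them, and the integral of this
number against $dr/r$ is $G$. If there is one, then $r<N/2$ and distinct pieces are
more than $r$ apart. Let $\len C$ be $1$ plus the sum of the gaps inside $C$.

For a cluster $C$ with nonzero charge, the arcs of length $r$ containing all its
cells have starting points in a set of length at least $r-\len C$. They meet no
other cell of $\Gamma\cup\{0\}$, so the integrand of $E$ is at least $1$ on them.
Since $\sum_C\len C\le k+\sum_{g_i\le r}g_i$,
\[
E\ge\int_1^\infty\#\{\text{charged $r$-clusters}\}\,\frac{dr}r-2k .
\]

A neutral $r$-cluster has $r\le4Ms(C)^{1+\eps}$, by \eqref{irred} if $C\ne\Gamma$ and
by centrality if $C=\Gamma$. If $t=r/(4M)\ge1$, it therefore has $|C|\ge t^\eps$ or
$\len C\ge t^{1-2\eps}$. So the number of neutral clusters is at most
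\[
kt^{-\eps}+kt^{2\eps-1}+\sum_{g_i\le r}\min(1,g_it^{2\eps-1}).
\]
For $t<1$ it is at most $k$. Its integral against $dr/r$ is thus at most
$3\eps G+C_{\eps,M}k$, and
\begin{equation}\label{self}
E\ge(1-3\eps)G-C_{\eps,M}k .
\end{equation}

\medskip\noindent\emph{B) The interaction.} Let $E_0=\int q(J)^2dJ$. For an integer
$j$ we have $j^2\le2j(j\pm1)+\1_{j\ne0}$. An arc with $q(J)\ne0$ has an end within
distance $1+\sum g_i$ of $0$. So the arcs of this kind which contain $0$ have
measure at most $C\log(2+\sum g_i)\le C(G+k)$. Hence $E_0\le2E+C(G+k)$.

Let $h$ and $H$ be primitives of $q$ and $q'$, and put
\[
b(x)=\int_{d(x,y)\ge1}|h(y)-h(x)|\,\kappa(d(x,y))\,dy .
\]
Then $\int b\le2E_0$ and $|\int q(J)q'(J)\,dJ|\le\int|H|\,b$. We can take
$H=\sum_{\Gamma'\ne\Gamma}H_{\Gamma'}+\sum_jH_j$. Here $H_{\Gamma'}$ is supported in a
shortest arc containing the cells of $\Gamma'$, with $\int|H_{\Gamma'}|\le s(\Gamma')$.
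The function $H_j$ accounts for the displacement of the point at a regular site $j$
of $X^\circ$. It is supported in the peak, with $\int|H_j|\le\vartheta$.

By \eqref{far}, $b$ varies by a bounded factor on the arc of radius
$Ms(\Gamma')^{1+\eps}/20$ around a site of $\Gamma'$. These arcs are disjoint for
contours with sizes in $[2^i,2^{i+1})$. Therefore
\[
\sum_{\Gamma'}\int|H_{\Gamma'}|\,b\le\frac CM\sum_{i\ge0}2^{-i\eps}\int b
\le\frac{C_\eps}ME_0 .
\]
For $x,x'$ in the cell of $j$ we have $b(x)\le Cb(x')+C|q|([j-3,j+3])$. Hence
$\sum_j\int|H_j|\,b\le C\vartheta(E_0+k)$.

For $M$ large and $\eta$ small, we get
$2|\int q(J)q'(J)\,dJ|\le\frac\eps2(E+G+k)$. With \eqref{self}, this proves the
lemma.
\end{proof}

\subsection{Summation over contours}

Fix $\Gamma$, and fix the numbers of points on and off the peak in each of its
cells. These cells contain at most $k$ points, so there are at most $8^k$ choices.
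Let $m$ be the number of these points minus the number of occupied peaks of
$\Gamma$.

Compare the weights of $X$ and $X^\circ$, and integrate against $w(x)dx$ over the
points in the cells of $\Gamma$. Besides Lemma \ref{lem:energy}, we have the
following factors.
\begin{itemize}
\item The terms $\chi$ involving the new points of $X^\circ$ add up to $O(k)$,
because the adjacent sites are regular in $X^\circ$.
\item In $X$, each point off the peaks gives a factor at most $\eta^2$. Each
additional point in an occupied peak gives, through $\chi$, a factor at most
$C\vartheta^\beta=C\eta^2$.
\item If $0\in\Gamma$, the cell of $0$ gives a factor at most $\eta^{-1}$ when $n=N$,
and at most $\eta$ when $n=N-1$.
\end{itemize}

Suppose that $\Gamma\subset\Xi$. Each nonempty cell contributes at least $1$ to $m$,
and by neutrality at most $m$ cells are empty. So $1\le k\le2m$ and
$\eta^{2m-1}\le\eta^{k/2}$. If $\Gamma\not\subset\Xi$, the same count gives
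$k\le2m+2$, and $\eta^{2m+1}\le\eta^{k/2}$. In both cases
\[
\P(\Gamma\text{ is the chosen contour})\le C^k\eta^{k/2}\prod_ig_i^{-p}.
\]
The set $\Gamma$ is determined by the $g_i$, the rank of $0$ in $\Gamma\cup\{0\}$, and
whether $0\in\Gamma$. Therefore
\[
\P(0\text{ is a defect})\le\sum_{k\ge1}2(k+1)\Big(C\sqrt\eta\sum_{g\ge1}g^{-p}\Big)^k .
\]
Since $p>1$, this is at most $1/4$ for small $\eta$. This proves \eqref{goal} and
Theorem \ref{thm:fail}.\qed

\section{Appendix: Classical facts}

\noindent\textbf{(A1) Doubling measures.} If $\nu$ is doubling and $J'\subset J$ are
intervals, then
\[
c\,(|J'|/|J|)^{D}\le\nu(J')/\nu(J)\le C\,(|J'|/|J|)^{\alpha},
\]
where $c,C,D,\alpha>0$ depend only on the doubling constant. In particular $\nu$ has
full support and no atoms. If $(\mu_n)$ is uniformly doubling, $\tau_n\to\infty$ and
$\nu_n([-1,1])=1$, then every subsequence has a further subsequence satisfying (H).

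\medskip\noindent\textbf{(A2) The four functions theorem} of Ahlswede and Daykin, in
the form of \cite[Theorem 2.1]{KR}. Consider a finite product of $\sigma$-finite
measures on totally ordered spaces. If $f_1,\dots,f_4\ge0$ satisfy
$f_1(x)f_2(y)\le f_3(x\vee y)f_4(x\wedge y)$ for all $x,y$, then
$\int f_1\int f_2\le\int f_3\int f_4$.

\medskip\noindent\textbf{(A3) Determinantal ensembles.} The $\beta=2$ ensemble
associated with a measure $w$ on an interval is determinantal. Its kernel
$\mathcal K$ is the Christoffel--Darboux projection kernel, and
\[
\Var Y(\varphi)=\frac12\iint(\varphi(x)-\varphi(y))^2\,\mathcal K(x,y)^2\,dw(x)\,dw(y).
\]
The number $Y(B)$ of points in a Borel set is distributed as a sum of independent
Bernoulli variables \cite{HKPV}. Consequently
$\max_k\P(Y(B)=k)\le C(\Var Y(B))^{-1/2}$, with an absolute constant.

\end{document}
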